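\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\def\qed{\hfill $\square$}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\ind{\operatorname{ind}}
\def\Re{\operatorname{Re}}

\begin{document}

\begin{center}
{\LARGE \bf A polynomial vector field with superexponential\\ growth of the number of periodic orbits}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Arnold asked whether the number of periodic orbits of period
at most $\tau$ that a polynomial vector field has in a compact ball of
$\R^m$ is bounded by an exponential function of $\tau$. We show that
the answer is negative, even if all the periodic orbits in the ball are
hyperbolic. The orbits bifurcate from weakly forced limit cycles, and
they are counted by the Poincar\'e index of a planar field whose first
component is Malkin's bifurcation function. The cycles are built from
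theta functions, so that this index is determined by a large solution
of an equation of Pell's type.
\end{abstract}

\vskip0.5cm\noindent {\bf 1. Introduction}

\noindent Artin and Mazur in \cite{AM} proved that a Nash map of a
compact Nash manifold into itself has at most $C^n$ isolated periodic
points of period $n$. The estimate comes from B\'ezout's theorem. This
argument does not apply to the system
\begin{equation}\label{np}
 \dot x=\psi(x),\qquad x\in\R^m,
\end{equation}
where $\psi$ is polynomial, because the flow is in general
transcendental. Given a closed ball $B\subset\R^m$, let $\Pi(\tau)$ be
the number of periodic orbits of (\ref{np}) that lie in $B$ and have
least period at most $\tau$. Arnold \cite{Ar} (see also the problems
dated 1994 in \cite{AP}) asked whether there is always a constant $C$
such that
\begin{equation}\label{bound}
 \Pi(\tau)\le Ce^{C\tau}\qquad\mbox{for all }\tau>0.
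\end{equation}
The example of a center shows that degenerate orbits must be set aside.
One either counts only the nondegenerate orbits or assumes that there
are no others.

Much is known outside the polynomial class. Kaloshin \cite{Kal} showed
that arbitrarily fast growth of the number of periodic points, along a
sequence of periods, is generic in Newhouse domains of finitely smooth
diffeomorphisms. Berger \cite{Ber} obtained such growth for locally
generic $C^\infty$ maps and for locally generic finitely smooth
families, and Asaoka \cite{As} found it among real-analytic
area-preserving maps. These constructions produce a very degenerate
periodic point, or a curve of periodic points, and split it into as
many points as desired. The splitting requires an unbounded number of
parameters and is not available for (\ref{np}). Indeed, once the degree
and a bound for the coefficients are fixed, Gabrielov's finiteness
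theorem bounds the number of nondegenerate orbits of period at most
$\tau$ in $B$; see Fran\c coise and Pugh \cite{FP} for the planar case.

Recent work on polynomial systems concerns growth with the degree
rather than with the period. Liu, Qin and Sun \cite{LQS} and Lundberg
\cite{Lun} constructed planar systems with many more limit cycles than
coefficients, and the preprint \cite{OAI} asserts a finite bound for
each degree. In $\R^3$ a single polynomial system can have infinitely
many hyperbolic cycles (see the discussion in \cite{NP}), and a
horseshoe gives exponential growth. We know of no earlier example that
violates (\ref{bound}).

Our tool is the bifurcation function of Malkin \cite{Mal} and Loud
\cite{Loud}. Let $\gamma$ be an $S$-periodic cycle of an autonomous
system, with $1$ as a simple multiplier, and let $z_0$ be a nontrivial
periodic solution of the adjoint linearized system. If an $S$-periodic
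term $\varepsilon\phi(t,x)$ is added to the system, then each simple
zero of
\begin{equation}\label{f0}
 f_0(\theta)=\int_0^S\left<z_0(t),\phi(t-\theta,\gamma(t))\right>dt
\end{equation}
generates an $S$-periodic solution. Makarenkov and Nistri \cite{MN}
regarded $f_0$ as one component of a planar vector field along the
cycle, and they obtained periodic solutions from the Poincar\'e index
of that field. The index needs no information on derivatives and
survives uniform approximation. Our field is similar, with a different
second component. For us $f_0$ is, up to normalization, the real part
of
\begin{equation}\label{Z}
 Z(\theta)=\frac1S\int_0^S y_1(t+\theta)\,y_2(t)\,dt,
\end{equation}
where $y_1,y_2$ are complex polynomials evaluated along the cycle. Only
the frequencies common to $y_1$ and $y_2$ appear in $Z$. If both
spectra are sparse, the first common frequency, and with it the index
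of $Z$, can be enormous compared with $S$.

In this paper we construct a system (\ref{np}) and a ball $B$ in which
every periodic orbit is hyperbolic and
\begin{equation}\label{main}
 \limsup_{\tau\to\infty}\frac{\log\Pi(\tau)}{\tau}=\infty .
\end{equation}
Hence (\ref{bound}) fails under both readings of the question. We take
for $y_1,y_2$ theta functions, whose frequencies are multiples of
squares, so that the common frequencies solve an equation of Pell's
type. Its successive solutions can be made to grow by a factor
exponential in $S$, which alone gives only exponential growth. To go
further we cancel an arbitrarily large number of the first solutions,
without increasing the period, the dimension or the degree. This is
done by a slow modulation of $y_1$ whose unwanted frequencies fall into
a gap in the set of values of the quadratic form.

Several ingredients are classical. Large units in quadratic orders of
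prime power conductor go back to Dirichlet, see Lagarias \cite{Lag}.
Gaps between norms are obtained from congruences, as in Richards
\cite{Ric}. The coding of a finite set by divisibility is an idea of
G\"odel \cite{God}. The differential equations for theta functions are
due to Jacobi, Weierstrass and Ramanujan. The last step combines
Lyapunov's quadratic forms with Liouville parameters, in the spirit of
Anosov and Katok \cite{AK}.

Section~2 contains three theorems. Theorem~1 provides functions
(\ref{Z}) of superexponential index. Theorem~2 converts the index into
periodic solutions of a family of forced systems with finitely many
parameters. Theorem~3, the main result, replaces the family by one
polynomial vector field. In Section~3 we compute the index in an
elementary example.

\vskip0.5cm\noindent {\bf 2. Main results.}

\noindent In what follows $T$ is a positive integer and $S=2\pi T$. For
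a continuous $S$-periodic function $Z:\R\to\C\setminus\{0\}$ we write
$\ind Z$ for its winding number on $[0,S]$. The coefficient of $u^l$ in
a power series $G$ is denoted by $[u^l]G$. For $|q|,|v|,|w|<1$ we put
$$
 \Theta(q)=\sum_{a\in\Z}q^{a^2},\qquad
 \ell(v,w)=\sum_{j\ge0}\sum_{d\ge1}(v^d-w^d)(vw)^{jd}.
$$

A system is called {\it admissible} if its unknowns are finitely many
real variables and angles modulo $2\pi$, and if its right-hand side is
a polynomial in the real variables, the parameters and the functions
$\cos\vartheta$, $\sin\vartheta$, $(5-4\cos\vartheta)^{-1}$, where
$\vartheta$ runs over the angles and the time $t$. A periodic solution
of a periodically forced system is {\it hyperbolic} if no multiplier
has modulus $1$. It is {\it nonresonant} if no product of two
multipliers, equal or not, has modulus $1$; this implies hyperbolicity.
Both kinds of solutions persist under periodic perturbations that are
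uniformly small together with their first derivatives in the unknowns.
A periodic orbit of (\ref{np}) is hyperbolic if the derivative of its
Poincar\'e map has no eigenvalue of modulus $1$.

We use the averaging theorem in the following form.

\vskip0.2cm\noindent ($A$) {\it Let $g(t,\xi)$ be smooth and
$S$-periodic in $t$, with mean $\bar g(\xi)$. Assume that
$\bar g(\xi_0)=0$ and that $\bar g'(\xi_0)$ is invertible. Then for
small $\varepsilon\ne0$ the system $\dot\xi=\varepsilon g(t,\xi)$ has
an $S$-periodic solution that tends uniformly to $\xi_0$ as
$\varepsilon\to0$, with monodromy matrix
$I+\varepsilon S\bar g'(\xi_0)+o(\varepsilon)$.}

\vskip0.2cm\noindent It follows from the implicit function theorem,
since the period map is
$\xi+\varepsilon S\bar g(\xi)+O(\varepsilon^2)$ in the $C^1$ sense.

\vskip0.3cm\noindent Our first result shows that the periodic solutions
of one polynomial system produce functions (\ref{Z}) of
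superexponential index.

\vskip0.2cm\noindent {\bf Theorem 1.} {\it There exist a polynomial
vector field $V$ on some $\R^{m_0}$, a ball $B_0\subset\R^{m_0}$ and
polynomials $Y_1,Y_2:\R^{m_0}\to\C$ with the following property. Let
$N\ge1$ be an integer and let $T=25^s$, where the integer $s$ is
sufficiently large in terms of $N$. Then $\dot x=V(x)$ has an
$S$-periodic solution $x_0$ in $B_0$ such that the function (\ref{Z})
with $y_j=Y_j\circ x_0$ has no zeros and satisfies
$$
 \ind Z\ge e^{NT}.
$$}

\noindent The proof rests on three lemmas. The first one gives an
equation with very sparse solutions, next to many equations with none.

\vskip0.2cm\noindent {\bf Lemma 1.} {\it For every integer $L\ge1$
there is a prime $c\ge17$ with the following property. Let $s\ge1$,
define $r$ by $5^s\le2^r<2\cdot5^s$, and put $T=25^s$, $T'=2\cdot4^r$,
so that $T'<8T$. Then:

1) for $1\le j\le L$ the equation $Ta^2-T'b^2=c+j$ has no integer
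solutions;

2) there are $p_1,p_2,p_3,p_4>0$ such that the values of $a^2$ on the
integer solutions of
\begin{equation}\label{pell}
 Ta^2-T'b^2=c
\end{equation}
are exactly the numbers $k_n=p_1p_4^n+p_2p_4^{-n}+p_3$, $n\in\Z$, and
\begin{equation}\label{kn}
 Tk_n\ge\frac c4\,e^{(|n|-1)T}\qquad\mbox{for }n\ne0.
\end{equation}}

\noindent {\bf Proof.} With $x=5^sa$ and $y=2^rb$, the form
$Ta^2-T'b^2$ is the norm $x^2-2y^2$ of $\xi=x+y\sqrt2$. Choose distinct
primes $\pi_1,\dots,\pi_L$ greater than $L$ and congruent to $3$ modulo
$8$. By Dirichlet's theorem there is a prime $c$ with
$$
 c\equiv17\pmod{40},\qquad c\equiv\pi_j-j\pmod{\pi_j^2},\quad 1\le j\le L.
$$
Since $2$ is not a square modulo $\pi_j$, a norm divisible by $\pi_j$
is divisible by $\pi_j^2$. This proves 1).

The ring $\Z[\sqrt2]$ is a principal ideal domain with a unit of norm
$-1$, and its units of norm $1$ are $\pm\eta^n$, where
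$\eta=3+2\sqrt2$. Write $\eta^n=u_n+v_n\sqrt2$. From $v_1=2$, $v_2=12$
and $\eta^3=99+70\sqrt2\equiv-1\pmod5$ we see that $5\mid v_n$ if and
only if $3\mid n$. For $i\ge1$ the binomial formula gives
\begin{equation}\label{binom}
 u_{in}\equiv u_n^i\pmod{v_n^2},\qquad
 v_{in}\equiv i\,u_n^{i-1}v_n\pmod{v_n^3}.
\end{equation}
The numbers $u_n$ and $v_n$ are coprime. Starting from $v_3=70$ and
applying (\ref{binom}) with $i$ prime, we obtain
\begin{equation}\label{ord}
 {\rm ord}_p(v_{3n})=1+{\rm ord}_p(n)\qquad\mbox{for }p=2,5\mbox{ and }n\ne0.
\end{equation}

We claim that for every $j\ge1$ there is an element of norm $c$ with
$5^j\mid x$ and $2^j\mid y$. Elements $\xi$ of norm $c$ exist because
$c\equiv1\pmod8$. For each of them $x$ is odd, $y$ is even, and
$(x^2,y^2)$ is congruent to $(0,4)$ or $(4,1)$ modulo $5$. In
particular $5\nmid y$. The product of the rational parts of
$\xi,\xi\eta,\xi\eta^{-1}$ is
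$x(9x^2-16y^2)\equiv-x(x^2+y^2)\equiv0\pmod5$, which settles the case
$j=1$. Let $\xi$ satisfy the claim for $j$, and put $n=3\cdot10^{j-1}$.
By (\ref{ord}), $v_n$ is $10^j$ times an integer prime to $10$. By
(\ref{binom}), the two coordinates of $\xi\eta^{in}$ are congruent
modulo $10^{j+1}$ to
$$
 u_n^{i-1}(u_nx+2iv_ny)\qquad\mbox{and}\qquad u_n^{i-1}(u_ny+iv_nx).
$$
A suitable residue of $i$ modulo $5$ makes the first divisible by
$5^{j+1}$, and a suitable residue modulo $2$ makes the second divisible
by $2^{j+1}$. The claim follows.

Fix $\xi_0=x+y\sqrt2$ of norm $c$ with $5^s\mid x$ and $2^r\mid y$.
Since $c$ is prime, every element of norm $c$ equals, up to sign and
conjugation, some
$$
 \xi_0\eta^n=(u_nx+2v_ny)+(u_ny+v_nx)\sqrt2 .
$$
This element satisfies the two divisibility conditions if and only if
$2^r5^s\mid v_n$. By (\ref{ord}) this means that $\eta^n$ is a power of
$\lambda=\eta^{3\cdot2^{r-1}5^{s-1}}$. Hence the values of $Ta^2$ are
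$$
 Tk_n=\tfrac14\left(\xi_0^2\lambda^{2n}+c^2\xi_0^{-2}\lambda^{-2n}+2c\right),\qquad n\in\Z .
$$
After multiplying $\xi_0$ by a power of $\lambda$ we have
$c\le\xi_0^2<c\lambda^2$, and so $Tk_n\ge c\lambda^{2|n|-2}/4$. Finally
$\eta^3>e^5$ gives $\lambda^2\ge\eta^{3T/5}>e^T$. \qed

\vskip0.3cm\noindent The second lemma represents an arbitrary
polynomial as one Taylor coefficient of an expression of fixed shape.
Only the exponents in the expression depend on the polynomial.

\vskip0.2cm\noindent {\bf Lemma 2.} {\it Let $W(k,p_1,\dots,p_5)$ be a
nonzero polynomial with integer coefficients, and put $p_6=-1$,
$p_7=1$. There are positive integers $L,h,\kappa$ and $e_\nu,H_\nu$,
$1\le\nu\le7$, such that the function
\begin{equation}\label{G}
 G(u)=\ell(u^{3\kappa+1},u^{\kappa+1})\prod_{\nu=1}^7
 \frac{1-(p_\nu u^{e_\nu})^{H_\nu}}{1-p_\nu u^{e_\nu}}
\end{equation}
satisfies $[u^L]\,G(u)(1+u^h)^k=W(k,p_1,\dots,p_5)$ for all integers
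$k\ge0$ and all real $p_1,\dots,p_5$.}

\vskip0.2cm\noindent {\bf Proof.} Each power of $k$ is an integer
combination of binomial coefficients, and signs can be absorbed by
$p_6$. Thus, for some power of two $H\ge2$,
\begin{equation}\label{Wsum}
 W=\sum w(i_1,\dots,i_6,i_8)\,p_1^{i_1}\cdots p_6^{i_6}\binom k{i_8},
\end{equation}
where all indices lie in $[0,H)$ and the coefficients $w$ are
nonnegative integers. Let $K$ be a large integer. Every integer $j\ge0$
has a unique expansion
$$
 j=i_1+Hi_2+\dots+H^5i_6+H^6i_7+H^6Ki_8,\qquad
 0\le i_1,\dots,i_6<H,\quad 0\le i_7<K,\quad i_8\ge0 .
$$
Put $C_j=p_1^{i_1}\cdots p_6^{i_6}\binom k{i_8}$, $D=16H^7K+5$ and
$d_j=D-8j$. If $i_8<H$ then $d_j>D/2$.

Fix $i_1,\dots,i_6,i_8<H$ and let $i_7$ vary. Then $d_j$ runs over the
numbers
$$
 5-8(i_1+\dots+H^5i_6)+8H^6n,\qquad (2H-i_8-1)K<n\le(2H-i_8)K .
$$
They lie in an odd residue class modulo $8H^6$ that does not depend on
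$K$. By the prime number theorem for arithmetic progressions, the
number of primes among them tends to infinity with $K$. Fix $K$ so
large that for each tuple we can select $w(i_1,\dots,i_6,i_8)$ such
primes. Let $A$ be the product of all the selected primes. They are
distinct, and $A>D/2$.

The number $d_j$ divides $A$ only if it is a selected prime. Indeed,
$d_j\equiv5\pmod8$ and $d_j\le D$. The first condition excludes the
divisor $1$, and also the negative divisors of $A$, which are congruent
to $3$ modulo $4$. The second excludes products of two or more selected
primes. Therefore (\ref{Wsum}) becomes
\begin{equation}\label{Wdiv}
 W=\sum_{j\ge0,\ d_j\mid A}C_j .
\end{equation}

Now set $\kappa=4A$, $e_\nu=8\kappa H^{\nu-1}$, $H_1=\dots=H_6=H$,
$H_7=K$, $h=8\kappa H^6K$ and $L=(2\kappa+1)A+\kappa D$. The product of
$(1+u^h)^k$ and the seven quotients in (\ref{G}) is
$\sum_jC_ju^{8\kappa j}$. By the definition of $\ell$,
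$$
 \ell(u^{3\kappa+1},u^{\kappa+1})=\sum{\rm sign}(d)\,u^{(2\kappa+1)n+\kappa d},
$$
where the sum is over $n\ge1$ and $d\in\Z$ such that $n/d$ is an odd
integer. A triple $(n,d,j)$ contributes to the coefficient of $u^L$
when
$$
 (2\kappa+1)n+\kappa d+8\kappa j=(2\kappa+1)A+\kappa D .
$$
This gives $n\equiv A\pmod\kappa$. Since $d\ge-n$, it also gives
$(\kappa+1)n\le L$, whence $n<2A+D<\kappa$. So $n=A$ and $d=d_j$. As
$A$ is odd, the coefficient is the right-hand side of (\ref{Wdiv}).
\qed

\vskip0.3cm\noindent {\bf Lemma 3.} {\it There are a holomorphic map
$J=(J_1,\dots,J_7)$ on the bidisc $|v|,|w|<1$ and polynomial maps
$R_1,R_2:\C^7\to\C^7$ such that
$$
 v\,\partial_vJ=R_1(J),\qquad w\,\partial_wJ=R_2(J),\qquad
 J_1(-q,-q)=\Theta(q),\qquad J_2=\ell .
$$}

\noindent {\bf Proof.} Put $p=vw$ and
$D_\pm=v\partial_v\pm w\partial_w$. These operators commute, $D_-p=0$
and $D_+p=2p$. Jacobi's triple product identity reads
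$$
 f(v,w):=\sum_{n\in\Z}(-1)^nv^{n(n+1)/2}w^{n(n-1)/2}
 =\prod_{j\ge0}(1-vp^j)(1-wp^j)(1-p^{j+1}).
$$
The series gives $f(-q,-q)=\Theta(q)$ and $D_+f=D_-^2f$. The product
gives $D_-f=-\ell f$. Consequently
\begin{equation}\label{heat}
 D_+f=(\ell^2-D_-\ell)f,\qquad D_+\ell=D_-^2\ell-2\ell D_-\ell .
\end{equation}
Let $E_2,E_4,E_6$ be the Eisenstein series in $p$ with constant term
$1$. By Ramanujan \cite{Ram},
\begin{equation}\label{ram}
 pE_2'=\frac{E_2^2-E_4}{12},\qquad pE_4'=\frac{E_2E_4-E_6}{3},\qquad
 pE_6'=\frac{E_2E_6-E_4^2}{2}.
\end{equation}
For $p\ne0$ we have $D_-\ell=\sum_{j\in\Z}vp^j(1-vp^j)^{-2}$. Hence
$D_-\ell+E_2/12$ is the expansion of $(2\pi i)^{-2}\wp$, see
(\cite{Sil}, Ch.~I, \S6). The equation $\wp''=6\wp^2-g_2/2$, with
$g_2=(2\pi i)^4E_4/12$, takes the form
\begin{equation}\label{wp}
 D_-^3\ell=6\left(D_-\ell+E_2/12\right)^2-E_4/24 .
\end{equation}
Let $J=(f,\ell,D_-\ell,D_-^2\ell,E_2,E_4,E_6)$. By (\ref{wp}) the
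algebra generated by these functions is invariant under $D_-$. By
(\ref{heat}), (\ref{ram}) and commutativity it is also invariant under
$D_+$. \qed

\vskip0.3cm\noindent {\bf Proof of Theorem 1.} Given $N$, apply Lemma~2
to
$$
 W=(k-p_1-p_2-p_3)\prod_{n=1}^N
 (k-p_1p_4^n-p_2p_5^n-p_3)(k-p_1p_5^n-p_2p_4^n-p_3),
$$
and apply Lemma~1 to the resulting $L$. The integers
$L,h,\kappa,e_\nu,H_\nu,c$ depend only on $N$. Let $s$ be so large that
$T$ exceeds $c+L$, $h$, $3\kappa+1$ and all the products $e_\nu H_\nu$.
Take $T',p_1,\dots,p_4$ from Lemma~1 and put $p_5=1/p_4$. Then $W$
becomes
$$
 W(k)=\prod_{|n|\le N}(k-k_n).
$$
For small $q,\rho>0$ define $u(t)=\rho e^{it/T}$ and
\begin{equation}\label{y}
 y_1(t)=e^{-i(c+L)t/T}\,G(u(t))\,
 \Theta\!\left(\tfrac14e^{it}(1+u(t)^h)\right),\qquad
 y_2(t)=\Theta\!\left(qe^{-iT't/T}\right).
\end{equation}

We first compute the index. The function $G$ is holomorphic in the unit
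disc. By Cauchy's estimate on $|u|=1/2$, the numbers
$W_l(k)=[u^l]\,G(u)(1+u^h)^k$ satisfy $|W_l(k)|\le M2^{l+k}$ for some
$M$. For $\rho<1/4$ we therefore have the absolutely convergent
expansion
$$
 y_1(t)=\sum_{a\in\Z}\sum_{l\ge0}4^{-a^2}\rho^lW_l(a^2)\,e^{i(Ta^2-c-L+l)t/T}.
$$
Substitution in (\ref{Z}) gives
$$
 Z(\theta)=\sum_{l\ge0}\rho^l\sum_{Ta^2-T'b^2=c+L-l}
 4^{-a^2}q^{b^2}W_l(a^2)\,e^{iT'b^2\theta/T}.
$$
By part 1) of Lemma~1 the inner sum is empty for $l<L$, and $W_L=W$ by
Lemma~2. So, as $\rho\to0$, the function $\rho^{-L}Z$ converges
uniformly to
$$
 Z_*(\theta)=\sum_{Ta^2-T'b^2=c}4^{-a^2}q^{b^2}W(a^2)\,e^{iT'b^2\theta/T}.
$$
In (\ref{pell}) the value of $b^2$ determines $a^2$, so terms of equal
frequency do not cancel. Moreover $W(k_n)\ne0$ for large $|n|$. Let
$b_*$ be the least value of $|b|$ among the solutions with
$W(a^2)\ne0$. The corresponding $a^2$ is some $k_n$ with $|n|>N$, and
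(\ref{kn}) yields
$$
 T'b_*^2=Tk_n-c\ge c\left(\tfrac14e^{NT}-1\right)\ge e^{NT}.
$$
The numbers $4^{-a^2}W(a^2)$ are bounded. We can thus fix $q\le1/2$ so
small that the harmonic with $|b|=b_*$ has larger modulus than the sum
of the moduli of all the others. Then $Z_*$ has no zeros and
$\ind Z_*=T'b_*^2$. The same holds for $Z$ when $\rho$ is small.

It remains to obtain (\ref{y}) from a fixed polynomial system. Decrease
$\rho$ so that the functions
\begin{equation}\label{list}
 p_\nu u^{e_\nu},\quad (p_\nu u^{e_\nu})^{H_\nu}\quad(1\le\nu\le7),\qquad
 u^{3\kappa+1},\quad u^{\kappa+1},\quad -u^h,\quad qe^{-iT't/T}
\end{equation}
have modulus at most $1/2$. Each of them, and also $e^{-i(c+L)t/T}$,
solves an equation $\dot z=i\omega z$ with a real constant
$|\omega|\le8$. Let $x_0(t)$ consist of the real and imaginary parts
of:

-- these functions $z$ and their constants $\omega$;

-- the functions $(1-z)^{-1}$, for $z$ in (\ref{list});

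-- the vectors $J(u^{3\kappa+1},u^{\kappa+1})$, $J(-q_1,-q_1)$ and
$J(-q_2,-q_2)$, where $q_1(t),q_2(t)$ are the arguments of $\Theta$ in
(\ref{y}).

\noindent The arguments of $J$ have modulus at most $1/2$, so $x_0$
stays in a ball independent of all our choices. Their logarithmic
derivatives are polynomials in $x_0$; in particular
$\dot q_1/q_1=i+i(h/T)u^h(1+u^h)^{-1}$. We also have $\dot\omega=0$ and
$\frac d{dt}(1-z)^{-1}=i\omega z(1-z)^{-2}$. Together with Lemma~3 this
shows that $\dot x_0=V(x_0)$ and $y_j=Y_j(x_0)$, where the polynomials
$V,Y_1,Y_2$ do not depend on $N,s,q,\rho$. Every component of $x_0$ is
$S$-periodic. \qed

\vskip0.3cm\noindent The solution $x_0$ is highly degenerate. The next
result turns it into a limit cycle and lets periodic solutions
bifurcate from that cycle.

\vskip0.2cm\noindent {\bf Theorem 2.} {\it There exist a constant $C_0$
and an admissible system
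\begin{equation}\label{fam}
 \dot\zeta=\Phi(t,\zeta,\mu),\qquad\mu\in\R^{m_2},
\end{equation}
with the following property. For $N$ and $T$ as in Theorem~1 there is a
parameter $\mu$, $|\mu|<C_0$, for which (\ref{fam}) has at least
$e^{NT}/T$ nonresonant $S$-periodic solutions whose real components are
less than $C_0$ in absolute value.}

\vskip0.2cm\noindent {\bf Remark 1.} {\it The dimension, the degree and
the number of parameters of (\ref{fam}) do not depend on $N$ and $T$.
For this reason we cannot remove the degeneracy of $x_0$ by an
arbitrary small perturbation.}

\vskip0.2cm\noindent We need two more lemmas. Put $m_1=m_0+m_0^2$.

\vskip0.2cm\noindent {\bf Lemma 4.} {\it There is $\Lambda>0$,
depending only on $V$ and $B_0$, with the following property. For every
$T$ and every $S$-periodic solution $x_0$ of $\dot x=V(x)$ in $B_0$
there are $\omega_1,\dots,\omega_{m_1}\in[0,\Lambda]\cap T^{-1}\Z$ and
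affine maps $U_j,U_j^*:\R^{m_0}\to\R^{m_0}$, with arbitrarily small
coefficients, such that
$$
 \dot x=V(x)+\sum_{j=1}^{m_1}\left(U_j(x)\cos\omega_jt+U_j^*(x)\sin\omega_jt\right)
$$
has a nonresonant $S$-periodic solution arbitrarily close to $x_0$.}

\vskip0.2cm\noindent {\bf Proof.} Let $\cal T$ be the space of pairs
$(v,M)$, where $v(t)$ is a vector and $M(t)$ a square matrix whose
entries are trigonometric polynomials with frequencies in
$[0,\Lambda]\cap T^{-1}\Z$. Consider
$$
 \dot x=V(x)+v(t)+M(t)x,\qquad \dot Y=(V'(x)+M(t))Y,\qquad
 x(0)=x_0(0),\quad Y(0)=I,
$$
and put ${\cal E}(v,M)=(x(S),Y(S))\in\R^{m_1}$. We show that
${\cal E}'(0)$ is onto when $\Lambda$ is large.

The variations $\xi=\delta x$ and $\Xi=(\delta Y)Y^{-1}$ satisfy
$$
 \dot\xi=V'(x_0)\xi+v+Mx_0,\qquad
 \dot\Xi=V'(x_0)\Xi-\Xi V'(x_0)+V''(x_0)\xi+M .
$$
This is a linear system with a matrix ${\cal A}(t)$ and the forcing
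term ${\cal B}(t)(v,M)=(v+Mx_0(t),M)$. The norms of $\cal A$, $\cal B$,
${\cal B}^{-1}$ and $\dot{\cal B}$ are bounded in terms of $V$ and
$B_0$. If ${\cal E}'(0)$ is not onto, the adjoint system
$\dot z=-{\cal A}^\top z$ has a solution $z\ne0$ such that
$g={\cal B}^\top z$ is orthogonal to $\cal T$ in $L^2(0,S)$. We have
$|\dot g|\le C|g|$, where $C\ge1$ depends only on $V$ and $B_0$.

Take $\Lambda=49C$ and let $\|\cdot\|$ be the norm of $L^2(0,S)$. The
Fourier series of $g$ contains only frequencies greater than $\Lambda$
in absolute value. Hence the primitive $g_1$ of $g$ with zero mean
satisfies $\|g_1\|\le\|g\|/\Lambda$. The inequality
$\sup|f|^2\le\|f\|^2/S+2\|f\|\,\|\dot f\|$ gives
$\sup|g|^2\le3C\|g\|^2$ and $\sup|g_1|^2\le3\|g\|^2/\Lambda$.
Integrating by parts, we get
$$
 \|g\|^2\le2\sup|g|\,\sup|g_1|+\|\dot g\|\,\|g_1\|
 \le\left(\tfrac67+\tfrac1{49}\right)\|g\|^2 ,
$$
which is impossible since $g\ne0$.

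So ${\cal E}'(0)$ is onto. It is then already onto on the span of $m_1$
elements of $\cal T$, each containing a single frequency. By the
inverse function theorem, $\cal E$ maps every neighborhood of $0$ in
this span onto a neighborhood of ${\cal E}(0)=(x_0(0),Y_0)$, where
$Y_0$ is the monodromy matrix of $x_0$. Choose the value
$(x_0(0),(1+\epsilon)Y_0)$ with $\epsilon>0$ small. The corresponding
solution is $S$-periodic and nonresonant. \qed

\vskip0.3cm\noindent The frequencies $\omega_j$ will be generated by
means of the function
$$
 F(t,\vartheta)={\rm Im}\,\frac1{(2-e^{i\vartheta})(2-e^{-it})}
 =\sum_{k,l\ge0}2^{-k-l-2}\sin(k\vartheta-lt).
$$
It may appear in an admissible system, since
$|2-e^{i\vartheta}|^2=5-4\cos\vartheta$.

\vskip0.2cm\noindent {\bf Lemma 5.} {\it Let $\omega\ge0$ belong to
$T^{-1}\Z$, and let $\bar F(\varphi)$ be the mean of
$F(t,\omega t+\varphi)$ over $[0,S]$. Then $\bar F(0)=0$ and
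$\bar F'(0)>0$.}

\vskip0.2cm\noindent {\bf Proof.} We have
$\bar F(\varphi)=\sum_{k\omega=l}2^{-k-l-2}\sin k\varphi$, and the sum
contains the term with $k=T$. \qed

\vskip0.3cm\noindent {\bf Proof of Theorem 2.} Apply Lemma~4 to the
solution $x_0$ of Theorem~1 and consider the admissible system
\begin{equation}\label{gen}
 \dot\vartheta_j=\omega_j+\varepsilon_1F(t,\vartheta_j),\quad 1\le j\le m_1,\qquad
 \dot x=V(x)+\sum_j\left(U_j(x)\cos\vartheta_j+U_j^*(x)\sin\vartheta_j\right).
\end{equation}
We write it as $\dot X=\Psi(t,X)$, with $X=(\vartheta,x)$. Put
$\vartheta_j=\omega_jt+\varphi_j$. By ($A$) and Lemma~5, for small
$\varepsilon_1>0$ the $j$-th equation has an $S$-periodic solution
close to $\omega_jt$. Its multiplier is greater than $1$ and tends to
$1$ as $\varepsilon_1\to0$. The solution given by Lemma~4 persists, and
the system is triangular. Hence (\ref{gen}) has a nonresonant
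$S$-periodic solution $X_*$ whose component $x_*$ is as close to $x_0$
as we wish.

From now on $Z$ denotes the function (\ref{Z}) with $y_j=Y_j\circ x_*$.
We take $x_*$ so close to $x_0$ that $Z$ has no zeros and its index is
unchanged. Then $\Re Z$ is alternately positive and negative at
$2\ind Z$ points of a period. If $\varepsilon_2$ is a small regular
value of $\Re Z$, the function $\Re Z-\varepsilon_2$ therefore has at
least $2\ind Z$ simple zeros in $[0,S)$.

We define (\ref{fam}) as the following system for
$\zeta=(X,\sigma,\tilde X)$, where $\sigma$ is an angle and
$\tilde X=(\tilde\vartheta,\tilde x)$:
\begin{equation}\label{coupled}
 \dot X=\Psi(t,X),\qquad
 \frac d{dt}(\sigma,\tilde X)=
 \Big[1+\varepsilon\big(\Re(Y_1(\tilde x)Y_2(x))-\varepsilon_2\big)\Big]
 \big(1,\Psi(\sigma,\tilde X)\big).
\end{equation}
The parameter $\mu$ consists of the $\omega_j$, the coefficients of
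$U_j,U_j^*$ and $\varepsilon,\varepsilon_1,\varepsilon_2$. It is
bounded independently of $N$ and $T$.

Take $X=X_*(t)$. For $\varepsilon=0$ the second system in
(\ref{coupled}) is autonomous and has the limit cycle
$\gamma(t)=(t,X_*(t))$, with $z_0=(1,0)$. The function (\ref{f0}) is
$f_0=S(\Re Z-\varepsilon_2)$. The cycle remains invariant for all
$\varepsilon$. On it, that is for $\tilde X=X_*(\sigma)$, the phase
$\theta=\sigma-t$ satisfies
$$
 \dot\theta=\varepsilon\left[\Re\big(Y_1(x_*(t+\theta))\,Y_2(x_*(t))\big)-\varepsilon_2\right].
$$
The mean of the bracket is $f_0(\theta)/S$. By ($A$), for small
$\varepsilon>0$ each simple zero of $f_0$ gives an $S$-periodic
solution of this equation, and hence of (\ref{coupled}). Its multiplier
along the cycle is real, differs from $1$, and tends to $1$ as
$\varepsilon\to0$.

The linearized equation for $\xi=\tilde X-X_*(\sigma)$ is
$\dot\xi=\dot\sigma\,\Psi'_X(\sigma,X_*(\sigma))\xi$, and $\sigma$
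increases by $S$ over a period. Thus the remaining multipliers are
those of $X_*$, each taken twice, and the solution is nonresonant for
small $\varepsilon$. Finally, the simple zeros of $f_0$ represent at
least $2\ind Z/T$ residues modulo $2\pi$, and $\sigma(0)$ tends to the
corresponding zero. So at least $2\ind Z/T\ge e^{NT}/T$ of these
solutions are distinct. Their real components stay close to $B_0$. \qed

\vskip0.3cm\noindent We can now answer Arnold's question.

\vskip0.2cm\noindent {\bf Theorem 3.} {\it There exist $m$, a
polynomial vector field $\psi$ on $\R^m$ and a closed ball $B$ such
that:

1) $B$ contains no equilibrium, and every periodic orbit contained in
$B$ is hyperbolic;

2) $\Pi(\tau)$ is finite for every $\tau$ and satisfies (\ref{main}).}

\vskip0.2cm\noindent {\bf Proof.} {\it Step 1: the parameters become
unknowns.} For $\alpha=(\alpha_0,\dots,\alpha_{m_2})\in(0,1)^{m_2+1}$
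consider the admissible system
\begin{equation}\label{base}
 \begin{array}{ll}
 \dot\chi_j=\alpha_j+w_j+w_jF(t,\chi_j),\qquad
 \dot w_j=w_j^2F(t,\chi_j),\quad & 0\le j\le m_2,\\[3pt]
 \dot\mu_j=w_j-w_0\mu_j, & 1\le j\le m_2,\\[3pt]
 \dot\zeta=\Phi(t,\zeta,\mu), &
 \end{array}
\end{equation}
where the $\chi_j$ are angles. For $0\le j\le m_2$ let $A_j$ be the
Jacobian matrix of the $j$-th pair of equations with respect to
$(\chi_j,w_j)$. Put $A_{m_2+1}=\Phi'_\zeta$ and $w_{m_2+1}=w_0$. For
$\beta\in[0,1]$ we append the linear equations
\begin{equation}\label{lyap}
 \dot Q_j+A_j^\top Q_j+Q_jA_j=w_j^4(I+\beta Q_j),\qquad 0\le j\le m_2+1,
\end{equation}
for symmetric matrices $Q_j$, which we equip with the Euclidean norm.
The system (\ref{base})--(\ref{lyap}) is admissible. The equations
(\ref{lyap}) will serve to exclude non-hyperbolic orbits from the ball.

Call an $S$-periodic solution of (\ref{base}) {\it good} if:

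-- it is hyperbolic;

-- all its real components are less than $C_0+1$ in absolute value;

-- for every $\beta\in[0,1]$, each equation (\ref{lyap}) along it has a
unique $S$-periodic solution, and this solution has norm less than $1$.

\noindent Let ${\cal U}_N$ be the set of $\alpha$ such that, for some
$T\ge N$, there are at least $e^{NT}/T$ good $S$-periodic solutions.
Good solutions persist under small changes of $\alpha$, so ${\cal U}_N$
is open.

\vskip0.1cm\noindent {\it Step 2: ${\cal U}_N$ is dense.} Any nonempty
open subset of $(0,1)^{m_2+1}$ contains a point
$\omega\in T^{-1}\Z^{m_2+1}$ if $T=25^s$ is large. Fix such a $T\ge N$
to which Theorem~2 applies, and let $\mu^*$ be the parameter it
provides. By persistence we may assume that all $\mu_j^*\ne0$. Put
$\mu_0^*=1$ and, for small $\delta>0$,
$$
 \delta_j=\delta\mu_j^*,\qquad\alpha_j=\omega_j-\delta_j .
$$
The estimates below refer to $\delta\to0$ with $T$ fixed.

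The substitution $\chi_j=\omega_jt+\varphi$, $w_j=\delta_j(1+y)$
transforms the $j$-th pair into
$$
 \dot\varphi=\delta_j\left[y+(1+y)F(t,\omega_jt+\varphi)\right],\qquad
 \dot y=\delta_j(1+y)^2F(t,\omega_jt+\varphi).
$$
By Lemma~5 the averaged field vanishes at the origin, with Jacobian
matrix
$$
 K_j=\begin{pmatrix}b_j&1\\ b_j&0\end{pmatrix},\qquad b_j>0 .
$$
The eigenvalues of $K_j$ are real and nonzero, and their sum is
nonzero. By ($A$) the pair has a hyperbolic $S$-periodic solution with
$w_j=\delta_j(1+o(1))$.

Since $w_0>0$, the equation for $\mu_j$ has a unique $S$-periodic
solution. It is hyperbolic and lies between the extreme values of
$w_j/w_0$, so it tends uniformly to $\mu_j^*$. The solutions of
Theorem~2 therefore persist. As (\ref{base}) is block triangular, we
obtain at least $e^{NT}/T$ hyperbolic solutions with the required
bounds.

It remains to solve (\ref{lyap}) along them. For $j=m_2+1$ the
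homogeneous equation converges to one whose multipliers are the
inverses of the pairwise products of the multipliers of a nonresonant
solution. None of these equals $1$. So the periodic solution is unique
and is $O(\delta^4)$.

For $j\le m_2$ put $\Sigma={\rm diag}(1,\delta_j)$ and
$Q=\Sigma Q_j\Sigma$. Then
$$
 \dot Q+\delta_j\left(K(t)^\top Q+QK(t)\right)=w_j^4(\Sigma^2+\beta Q),
$$
where $\delta_jK(t)$ is the Jacobian matrix in the variables
$(\varphi,y)$. The matrix $K(t)$ is bounded and its mean tends to
$K_j$. The monodromy operator of the homogeneous equation is thus
$I-\delta_jS{\cal L}+o(\delta)$, where ${\cal L}Q=K_j^\top Q+QK_j$. The
eigenvalues of $\cal L$ are the pairwise sums of those of $K_j$, so
$\cal L$ is invertible. Hence the periodic solution is unique,
$Q=O(\delta^3)$ and $Q_j=O(\delta)$. All these estimates are uniform in
$\beta\in[0,1]$, and so $\alpha\in{\cal U}_N$ for small $\delta$.

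By Baire's theorem we can now fix $\alpha\in\bigcap_N{\cal U}_N$ with
all coordinates irrational.

\vskip0.1cm\noindent {\it Step 3: the polynomial field.} Add the
equation $\dot t=1$ to (\ref{base})--(\ref{lyap}) and regard $t$ as an
angle. Multiply all the right-hand sides by a common denominator
$\Delta$, a product of factors $5-4\cos\vartheta$. Since $\Delta\ge1$,
this preserves the orbits and their Poincar\'e maps and does not
increase the periods.

Replace each angle $\vartheta$ by a complex variable $z$, writing
$\Re z$ and ${\rm Im}\,z$ for $\cos\vartheta$ and $\sin\vartheta$. Each
equation $\dot\vartheta=R$, where $R$ is now a real polynomial, is
replaced by
$$
 \dot z=iRz+(1-|z|^2)z .
$$
Finally add one real variable $v$ with
$\dot v=\sum(1-|z|^2)-\beta v$, the sum being taken over all the
variables $z$. This defines a polynomial field $\psi$, depending on
$\beta$. The manifold $\cal M$ on which all $|z|=1$ and $v=0$ is
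invariant and carries the previous system. For $\beta>0$, a periodic
orbit of period $\tau$ on $\cal M$ has the multipliers $e^{-2\tau}$ and
$e^{-\beta\tau}$ in the normal directions.

Let $B$ be a closed ball about the origin, of radius $\varrho>1$, which
contains every point of $\cal M$ at which the real variables of
(\ref{base}) are at most $C_0+1$ in absolute value and all
$\|Q_j\|\le1$. This ball does not depend on $\beta$.

System (\ref{base}) does not involve $\beta$ and has at most countably
many hyperbolic periodic solutions. Along any periodic solution each
$w_j$ has no zeros. Otherwise $w_j$ would vanish identically, and
$\dot\chi_j=\alpha_j$ would contradict the irrationality of $\alpha_j$.
The multipliers of the homogeneous part of (\ref{lyap}) are their
values at $\beta=0$ times $\exp(\beta\int w_j^4\,dt)$. So for each
periodic solution only finitely many $\beta$ produce a multiplier of
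modulus $1$. We fix $\beta\in(0,1/\varrho)$ for which this happens
along no hyperbolic periodic solution of (\ref{base}).

\vskip0.1cm\noindent {\it Step 4: conclusion.} Consider an equilibrium
or a periodic orbit in $B$. Each $|z|$ solves the scalar equation
$\dot r=r(1-r^2)$, so it is identically $0$ or $1$. Then $\beta v$
equals the number of vanishing variables $z$. Since
$|v|\le\varrho<1/\beta$, this number is zero and the orbit lies on
$\cal M$. There $\dot t=\Delta>0$. Thus the orbit is not an
equilibrium, and it comes from a $2\pi n$-periodic solution of
(\ref{base})--(\ref{lyap}) for some integer $n$.

Let $\xi\ne0$ be a complex solution of $\dot\xi=A_j\xi$ along it. Since
$\beta\|Q_j\|<1$, equation (\ref{lyap}) gives
$$
 \frac d{dt}\left(\bar\xi^\top Q_j\xi\right)=w_j^4\,\bar\xi^\top(I+\beta Q_j)\xi>0 .
$$
This excludes $\xi(2\pi n)=\lambda\xi(0)$ with $|\lambda|=1$. The
multiplier $\exp(-\int w_0\,dt)$ of the equations for $\mu_j$ also
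differs from $1$. Hence the solution of (\ref{base}) is hyperbolic, and
by the choice of $\beta$ so is the whole orbit. This proves 1).

For orbits of period at most $\tau$ we have $2\pi n\le\tau\max\Delta$.
For each $n$, the initial values of the $2\pi n$-periodic solutions
lying in $B$ form a compact set of isolated points. So $\Pi(\tau)$ is
finite.

Finally, for every $N$ there is $T\ge N$ with at least $e^{NT}/T$ good
solutions. Each of them gives a periodic orbit in $B$ of period at most
$2\pi T$. Solutions that give the same orbit differ by a time shift in
$2\pi\Z$, so each orbit arises at most $T$ times. Therefore
$$
 \Pi(2\pi T)\ge e^{NT}/T^2 ,
$$
and (\ref{main}) follows because $N$ is arbitrary. \qed

\vskip0.2cm\noindent {\bf Remark 2.} {\it The dimension $m$ is large
and we have not tried to reduce it. We do not know whether
(\ref{bound}) can fail in $\R^3$. The growth is obtained along a sparse
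sequence of periods and in a special family, so Theorem~3 says nothing
about typical polynomial fields.}

\vskip0.5cm\noindent {\bf 3. An example.}

\noindent The relation between the index and Pell's equation can be
seen without the modulation of Lemma~2. Let $T$ be a positive integer
that is not a square, and put
$$
 y_1(t)=e^{-it/T}\,\Theta\!\left(\tfrac14e^{it/T}\right),\qquad
 y_2(t)=\Theta\!\left(\tfrac14e^{-it}\right)-1 .
$$
By Lemma~3 these functions are polynomials in an $S$-periodic solution
of a polynomial system. The system, the polynomials and a ball
containing the solution do not depend on $T$.

\vskip0.2cm\noindent {\bf Proposition 1.} {\it Let $(a_1,b_1)$ be the
least solution of $a^2-Tb^2=1$ in positive integers. Then the function
(\ref{Z}) has no zeros and $\ind Z=Tb_1^2$.}

\vskip0.2cm\noindent {\bf Proof.} The frequencies of $y_1$ are
$(a^2-1)/T$, and those of $y_2$ are $-b^2$ with $b\ne0$. Hence
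$$
 Z(\theta)=4\sum_{a,b\ge1,\ a^2-Tb^2=1}4^{-a^2-b^2}e^{ib^2\theta}.
$$
The exponents $a^2+b^2$ are distinct, so the moduli of all the terms
after the first add up to at most one third of the modulus of the
first. The first term has index $Tb_1^2$ on $[0,2\pi T]$. \qed

\vskip0.2cm\noindent The proof of Theorem~2 applies unchanged and gives
at least $2b_1^2$ hyperbolic $S$-periodic solutions. For $T=61$ one has
$(a_1,b_1)=(1766319049,\,226153980)$, which yields more than $10^{17}$
solutions of period $122\pi$.

This example does not contradict (\ref{bound}), because
$\log b_1=O(\sqrt T\log T)$. In Lemma~1 both coefficients of the form
are of order $T$, and this brings the ratio of successive solutions up
to $e^T$. Lemma~2 and the gap in Lemma~1 then allow us to skip as many
of these solutions as we wish.

\end{document}
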